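\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}

\title{Symplectic leaves, virtualization and Calogero--Moser spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
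We prove Bonnaf\'e's conjecture on the fixed loci of Calogero--Moser spaces: the normalization of the closure of any symplectic leaf is again a Calogero--Moser space. The result holds for every complex reflection group, every parameter and every finite group of automorphisms coming from the normalizer. Our method is a virtualization map compatible with Levi restriction, which reduces the problem to rank one and determines the new parameter. As an application, we prove Bonnaf\'e's conjectural formula for Calogero--Moser families under a regular automorphism. We also extend the description of leaves to all symplectic reflection algebras, and to filtered deformations of conical symplectic singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \textit{Calogero--Moser space} $\cZ_c(V,W)$ of a complex reflection group $W\subset\GL(V)$ was introduced by Etingof--Ginzburg \cite{EG} as the spectrum of the center of the rational Cherednik algebra at $t=0$. It is a Poisson deformation of $(V\times V^*)/W$, depending on a parameter $c$, with a $\C^*$-action and finitely many symplectic leaves \cite{BG}. Bonnaf\'e--Rouquier \cite{BR} have proposed it as a replacement for the Lie theory that most complex reflection groups lack. In this program the fixed loci of automorphisms play the role of $d$-Harish-Chandra theory \cite{Bo3}.

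Let $\tau$ be an element of finite order in the normalizer of $W$ which fixes $c$. Bonnaf\'e--Rouquier conjectured that the irreducible components of the fixed locus $\cZ_c(V,W)^\tau$ are Calogero--Moser spaces of subquotients of $W$ \cite[Conjecture FIX]{BR}. Bonnaf\'e \cite{Bo1} then classified the symplectic leaves of this locus, extending the work of Bellamy \cite{Bel1} and Losev \cite{Lo1} for $\tau=1$. A leaf $\mathcal L$ determines a subspace $U\subset V$ and a subquotient $N$ of $W$ acting on $U$. His conjecture is that, for some parameter $l$, the normalization of the closure of $\mathcal L$ satisfies
\begin{equation}\label{conj}
\overline{\mathcal L}^{\,\mathrm{nor}}\simeq \cZ_l(U,N)
\end{equation}
as Poisson varieties with $\C^*$-action.

Bonnaf\'e--Maksimau \cite{BM} treated smooth Calogero--Moser spaces with $\tau$ a root of unity. Further cases, among them $c=0$ and some groups of classical type or small rank, are collected in \cite{Bo1}. Maksimau \cite{Mak} treated the groups $G(\ell,1,n)$, and Bellamy--Maksimau--Schedler \cite{BMS} the leaves for all wreath products. These proofs use quiver varieties or explicit equations. To our knowledge no general argument was available, and the conjecture was open for most exceptional groups.

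We prove \eqref{conj} in all cases (Theorem \ref{thm:fold}), and allow any finite group of automorphisms in place of $\langle\tau\rangle$. The parameter $l$ is read off from the leaves of dimension two of parabolic subgroups (Theorem \ref{thm:main}).

The plan of the proof has a parallel in the work of Azenhas--Tarighat Feller--Torres \cite{ATT} on cactus groups. They study crystals of type $C_n$ through Baker's \textit{virtualization map} \cite{Ba} into type $A_{2n-1}$. Their main point is that this map carries the Levi restriction to a sub-diagram into the Levi restriction to the unfolded sub-diagram, so that the two structures can be compared one sub-diagram at a time. We use their terminology, though no result about crystals. Our virtualization map is a morphism
\[
E:\cZ_l(U,N)\longrightarrow\cZ_c(V,W).
\]
It is easily written down on an open set, where it is compatible with restriction to parabolic subgroups (Section \ref{sec:levi}). A hyperplane of $U$ takes the place of a node of the folded diagram, and its pointwise stabilizer takes the place of the unfolded sub-diagram. In Section \ref{sec:virt} we solve the resulting problem in rank one and show that these solutions determine $E$. Restriction to parabolic subgroups is due to Bezrukavnikov--Etingof \cite{BE}. Identifying two normal varieties by comparing them in codimension one is a familiar device; see \cite{BFN} for Coulomb branches.

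As an application, in Subsection \ref{sec:regular} we consider a regular automorphism $\tau$. We prove the formula conjectured in \cite{Bo2}, which relates the Calogero--Moser families of $W$ to those of the centralizer of $\tau$ (Theorem \ref{thm:fam}). We deduce a closed expression for $l$, linear in $c$ (Corollary \ref{cor:param}). This is illustrated in Subsection \ref{sec:examples}.

Section \ref{sec:sing} goes beyond complex reflection groups. By a separate argument we show that the normalized leaf closures of a filtered deformation of a conical symplectic singularity are again such deformations (Theorem \ref{thm:sing}). In particular the analogue of \eqref{conj} holds for every symplectic reflection algebra.

\section{Basics}\label{sec:basics}

Let $V$ be a finite-dimensional complex vector space and $G\subset\GL(V)$ a finite group. We do not assume that $G$ is generated by reflections; this freedom is needed in Section \ref{sec:fold}. For each reflection $s\in G$, fix a linear form $\alpha_s$ with kernel $V^s$. A \textit{parameter} is a complex function $c$ on the set of reflections which is invariant under conjugation. Its restriction to a subgroup is also denoted by $c$.

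Let $\delta\in\C[V]^G$ define the union of the reflecting hyperplanes, and put
\[
V^\reg=\{\delta\ne0\},\qquad R=\C[V^\reg\times V^*]=\cO(T^*V^\reg).
\]
For $\xi\in V$, the \textit{momentum} $p_\xi\in R$ is $\xi$ viewed as a function on $V^*$. We have $\{p_\xi,f\}=\partial_\xi f$ for $f\in\C[V]$. The \textit{order} of an element of $R\rtimes G$ is its degree in the momenta.

\begin{definition}
The \textit{rational Cherednik algebra} $\bH=\bH_c(V,G)$ at $t=0$ is the subalgebra of $R\rtimes G$ generated by $\C[V]$, $G$ and the Dunkl elements
\begin{equation}\label{dunkl}
y_\xi=p_\xi+\sum_s c(s)\frac{\alpha_s(\xi)}{\alpha_s}\,s,\qquad \xi\in V.
\end{equation}
Its center is $Z=Z_c(V,G)$, and $\cZ=\cZ_c(V,G)=\Spec Z$ is the \textit{Calogero--Moser space}.
\end{definition}

We use the following facts from \cite{EG}; see also \cite{BR}.
\begin{itemize}
\item[(B1)] The $y_\xi$ generate a polynomial algebra $\C[y]\simeq\C[V^*]$, and multiplication $\C[V]\otimes\C G\otimes\C[y]\to\bH$ is bijective.
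\item[(B2)] $Z=\bH\cap R^G$ is a normal domain and a Poisson subalgebra of $R^G$, with $Z[\delta^{-1}]=R^G$. Its associated graded algebra for the order is $\C[V\times V^*]^G$.
\item[(B3)] $Z$ contains $\C[V]^G$ and $\C[y]^G$. The resulting map $(\pi,\pi^*):\cZ\to V/G\times V^*/G$ is finite of degree $|G|$.
\item[(B4)] Give linear forms on $V$ degree $1$ and momenta degree $-1$. This grading defines the $\C^*$-action. For dual bases $(x_j)$ and $(\xi_j)$, the \textit{Euler element}
\[
\eu=\sum_jx_jp_{\xi_j}=\sum_jx_jy_{\xi_j}-\sum_sc(s)s
\]
lies in $Z$, and $\{\eu,f\}=\deg(f)f$ for homogeneous $f$.
\item[(B5)] There is a Poisson isomorphism $\cZ_c(V,G)\simeq\cZ_{c'}(V^*,G)$, for some $c'$, which reverses the grading and exchanges $\pi$ and $\pi^*$, up to a sign.
\end{itemize}
The closures of the symplectic leaves of $\cZ$ are its irreducible closed Poisson subvarieties \cite{BG}. We call them \textit{leaf closures}. A point is \textit{cuspidal} if it is a leaf. By (B4), a cuspidal point is fixed by $\C^*$, so it lies over $(0,0)$.

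\begin{example}\label{ex:cyclic}
Let $G$ be cyclic of order $e\geq 1$, acting on a line with coordinate $x$ and momentum $p$. Put $k_i=\sum_sc(s)\det(s)^i$ for $i\in\mathbb Z/e$. Every family $(k_i)$ with sum zero arises from a unique $c$. We have $xy=xp+\sum_sc(s)s$, and conjugation by $x$ permutes cyclically the eigenvalues $k_i$ of the last sum. Hence $y^e=x^{-e}\prod_i(xp+k_i)$. By (B2),
\[
Z=\C\Big[\,x^e,\ xp,\ x^{-e}\prod_i(xp+k_i)\Big].
\]
\end{example}

\subsection{Parabolic subgroups}
A \textit{parabolic subgroup} $P$ of $G$ is the stabilizer $G_b$ of a point $b\in V$. Write $V=V_P\oplus V^P$, with $V_P$ stable under $P$. It follows from \eqref{dunkl} that
\begin{equation}\label{product}
\cZ_c(V,P)=\cZ_c(V_P,P)\times T^*V^P,
\end{equation}
and that the Euler element is the sum of those of the two factors. We put
\[
V(P)=\{b\in V: G_b\subset P\}.
\]
This set is open. The map $V(P)/P\to V/G$ is \'etale, because $P_b=G_b$ for $b\in V(P)$.

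\section{Symplectic leaves and Levi restrictions}\label{sec:levi}

The next lemma is a form of the Bezrukavnikov--Etingof isomorphism \cite{BE,Bel1}; compare \cite{Et}. We include a proof because we need the map to be the identity in the coordinates of $R$.

\begin{lemma}\label{lem:levi}
Let $P$ be parabolic, and let $\cZ_c(V,P)|_{V(P)}$ be the part of $\cZ_c(V,P)$ over $V(P)/P$. The quotient map $T^*V^\reg/P\to T^*V^\reg/G$ induces an isomorphism
\[
\cZ_c(V,P)|_{V(P)}\simeq\cZ_c(V,G)\times_{V/G}V(P)/P .
\]
In particular it induces an \'etale Poisson map $\rho_P^G:\cZ_c(V,P)|_{V(P)}\to\cZ_c(V,G)$.
\end{lemma}

\begin{proof}
The two sides are given by sheaves, on $V(P)/P$, of subrings of the field $\C(T^*V)^P$. It suffices to compare them after completion at each $b\in V(P)$. Since $P_b=G_b$, it is enough to show for any $G$ that $Z_c(V,G)$ and $Z_c(V,G_b)$ have the same completion at $b$.

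Extend scalars from $\C[V]^G$ to its completion at the image of $b$. Then $\C[V]$ becomes $\widehat\cO=\prod_{a\in Gb}\widehat\cO_a$, with idempotents $\varepsilon_a$. The algebra $\bH$ becomes the algebra $\widehat\bH$ generated by $\widehat\cO$, $G$ and the $y_\xi$.

If $a\neq a'$, a reflection $s$ contributes to $\varepsilon_ay_\xi\varepsilon_{a'}$ only when $sa'=a$. In that case $\alpha_s(a)\ne0$, so $\varepsilon_ay_\xi\varepsilon_{a'}\in\widehat\cO\rtimes G$. The reflections contributing to $\varepsilon_by_\xi\varepsilon_b$ are those which fix $b$, so this is the Dunkl element of $G_b$.

Let $B$ be the algebra with unit $\varepsilon_b$ generated by $\widehat\cO_b$, $G_b$ and the $\varepsilon_by_\xi\varepsilon_b$. It is the completion of $\bH_c(V,G_b)$ at $b$. The sum $\bigoplus_{g,h\in G/G_b}gBh^{-1}$ is a subalgebra of $\widehat\bH$. It contains $\widehat\cO$ and $G$, and by the previous paragraph it contains each $y_\xi$. Thus $\widehat\bH$ is a matrix algebra over $B$, and multiplication by $\varepsilon_b$ identifies their centers. Centers commute with flat base change, so the lemma follows.
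\end{proof}

The maps $\rho_P^G$ are determined on a dense open set. Hence they are compatible with the action of the normalizer $N_G(P)$, and
\begin{equation}\label{trans}
\rho_P^G=\rho_Q^G\circ\rho_P^Q\qquad\text{for parabolic subgroups }P\subset Q.
\end{equation}

\begin{lemma}\label{lem:point}
A leaf closure $\cY$ contained in $\pi^{-1}(0)$ is a point.
\end{lemma}

\begin{proof}
By (B3), $\cO(\cY)$ is a finitely generated graded $\C[y]^G$-module. Its part of degree zero is therefore a finite-dimensional domain, and $\eu$ is constant on $\cY$. By (B4), all homogeneous functions of nonzero degree vanish on $\cY$. So $\cY$ lies in the finite fiber over $(0,0)$.
\end{proof}

Let $P$ be parabolic and let $z$ be a cuspidal point of $\cZ_c(V_P,P)$. We put
\begin{equation}\label{data}
U=V^P,\qquad U^\circ=\{b\in V:G_b=P\},\qquad N=\{g\in N_G(P):gz=z\}/P.
\end{equation}
The group $N$ acts faithfully on $U$ and freely on its open subset $U^\circ$. We identify $U^*$ with the annihilator of $V_P$ in $V^*$. Using \eqref{product}, define $\cY(P,z)$ to be the closure of $\rho_P^G(\{z\}\times T^*U^\circ)$. The following is the parametrization of Bellamy \cite{Bel1} and Losev \cite{Lo1}, with a chart added.

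\begin{proposition}\label{prop:leaves}
The leaf closures of $\cZ_c(V,G)$ are the varieties $\cY(P,z)$. The map $\rho_P^G$ identifies $T^*U^\circ/N$ with the open part of $\cY(P,z)$ lying over the image of $U^\circ$ in $V/G$. This identification preserves Poisson brackets and gradings.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the image of $U^\circ$ in $V/G$. The preimage of $\overline\Sigma$ in $V(P)/P$ is $U^\circ$, and $U^\circ\to\Sigma$ is an \'etale Galois covering with group $N_G(P)/P$. By Lemma \ref{lem:levi} and \eqref{product}, the pullback of $\pi^{-1}(\Sigma)$ to $U^\circ$ is $F\times T^*U^\circ$, where $F$ is the fiber of $\cZ_c(V_P,P)$ over $0\in V_P/P$. The translates of $\{z\}\times T^*U^\circ$ under the Galois group are equal or disjoint, and its stabilizer is $N$. Its image is therefore a closed subvariety of $\pi^{-1}(\Sigma)$ isomorphic to $T^*U^\circ/N$. Since $\rho_P^G$ is \'etale, Poisson and $\C^*$-equivariant, $\cY(P,z)$ is a leaf closure with the stated chart.

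Conversely, let $\cY$ be a leaf closure, and let $P$ be the stabilizer of a point over a general point of $\pi(\cY)$. Then $\pi(\cY)\subset\overline\Sigma$. Take an irreducible component of the preimage of $\cY$ under $\rho_P^G$, and close it up in \eqref{product}. The result is a Poisson subvariety. It is thus stable under translations of $T^*U$, and has the form $\cY'\times T^*U$ with $\cY'\subset F$ a leaf closure. By Lemma \ref{lem:point}, $\cY'$ is a cuspidal point $z$, and $\cY=\cY(P,z)$.
\end{proof}

\begin{lemma}\label{lem:symbol}
Let $g\in\C[V^*]^G$ be homogeneous of degree $m$. The pullback of $g(y)\in Z$ to $T^*U^\circ$ is $g|_{U^*}$ plus terms of order less than $m$.
\end{lemma}

\begin{proof}
In $R$ we have $g(y)=g(p)+(\text{terms of order}<m)$. Expand it as $\sum_Ig_Ip^I$, where $p^I$ runs over the monomials in the momenta along $U$. By Lemma \ref{lem:levi} and \eqref{product}, each $g_I$ is a regular function on the part of $\cZ_c(V_P,P)\times U$ over $V(P)/P$. It vanishes if $|I|>m$. If $|I|=m$, it is the constant coefficient of $p^I$ in $g|_{U^*}$. Now evaluate at $z$.
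\end{proof}

\section{Virtualization}\label{sec:virt}

Fix a leaf closure $\cY=\cY(P,z)$, with $U$ and $N$ as in \eqref{data}, and let $Y$ be its normalization. By Proposition \ref{prop:leaves}, $\cO(Y)$ is a graded subring of $\C(T^*U)^N$. It contains $\C[U]^N$, since these functions are integral over $\C[V]^G$. We obtain a morphism
\[
\varpi:Y\to U/N,\qquad \varpi^{-1}(U^\circ/N)=T^*U^\circ/N.
\]
Proposition \ref{prop:leaves} shows that $\dim\pi(\cY)=\frac12\dim\cY=\dim U$. By (B5), also $\dim\pi^*(\cY)=\dim U$. Since $(\pi,\pi^*)$ is finite,
\begin{equation}\label{equidim}
\dim\varpi^{-1}(F)\le\dim F+\dim U\qquad\text{for every closed }F\subset U/N.
\end{equation}

\subsection{Leaves of dimension two}

\begin{proposition}\label{prop:rank1}
Suppose that $U$ is a line, with coordinate $x$ and momentum $p$, and let $e=|N|$. There is a unique monic polynomial $f$ of degree $e$ such that
\[
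\cO(Y)=\C[\,x^e,\ xp,\ x^{-e}f(xp)\,].
\]
The roots of $f$ are the numbers $\eu(z')-\eu(z)$, where $z'$ runs over the $\C^*$-fixed points of $\cY$.
\end{proposition}

\begin{proof}
We have $\cO(Y)\subset\C[x^{\pm e},xp]$, so all degrees in $\cO(Y)$ are multiples of $e$. This ring contains $x^e$. It also contains $xp$, since $\eu$ restricts to $xp+\eu(z)$. Hence
\begin{equation}\label{positive}
\cO(Y)_0=\C[xp],\qquad \cO(Y)_{je}=x^{je}\,\cO(Y)_0\quad(j\ge0).
\end{equation}

Apply the same reasoning after the isomorphism (B5). It gives a line $U'\subset V^*$ and a group $N'$, of order $e'$, such that $\pi^*$ factors through $U'/N'$. The coordinate of $U'/N'$ is a function $\eta\in\cO(Y)$ of degree $-e'$. All degrees are multiples of $e'$, and $\cO(Y)_{-je'}=\eta^j\cO(Y)_0$ for $j\geq0$. Comparing with \eqref{positive} gives $e'=e$. So $\cO(Y)$ is generated by $x^e$, $xp$ and $\eta$. After scaling, $\eta=x^{-e}f(xp)$ for a unique monic polynomial $f$.

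As $G$ is finite, there is a homogeneous $g\in\C[V^*]^G$, of degree $m>0$, which does not vanish on $U^*$. By Lemma \ref{lem:symbol}, the pullback of $g(y)$ to $Y$ has order exactly $m$. It comes from $U'/N'$, so it is a nonzero multiple of $\eta^{m/e}$. Therefore $\deg f=e$.

Thus $Y$ is the surface $X\eta=f(t)$, where $X=x^e$ and $t=\eu-\eu(z)$. Its fixed points are given by $X=\eta=f(t)=0$, and they map onto those of $\cY$.
\end{proof}

\subsection{The virtual parameter}\label{sec:param}
The complement of $U^\circ$ in $U$ is a finite union of subspaces. Let $\cA$ be the set of hyperplanes among them. It contains every reflecting hyperplane of $N$. For $H\in\cA$, let $\alpha_H$ be a linear form on $U$ with kernel $H$. Let $Q=G_H$ and $N_H$ be the pointwise stabilizers of $H$ in $G$ and in $N$, and put $e_H=|N_H|$.

The subgroup $Q\supset P$ is parabolic, with $V^Q=H$. Thus $U=(U\cap V_Q)\oplus H$, and the first summand is a line. The pair $(P,z)$ defines a leaf closure of dimension two in $\cZ_c(V_Q,Q)$, and the group \eqref{data} for this leaf is $N_H$. Proposition \ref{prop:rank1} attaches to it a polynomial
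\[
f_H(t)=\prod_{i\in\mathbb Z/e_H}(t+m_{H,i}).
\]
This polynomial depends only on the $N$-orbit of $H$. Number its roots in the same way along each orbit, and put
\begin{equation}\label{l}
a_H=\frac1{e_H}\sum_im_{H,i},\qquad l_{H,i}=m_{H,i}-a_H .
\end{equation}
By Example \ref{ex:cyclic}, there is a unique parameter $l$ for $(U,N)$ with
\[
\sum_{s\in N_H\setminus\{1\}}l(s)\det(s)^i=l_{H,i}\qquad\text{for all $H$ and $i$.}
\]
We call $l$ the \textit{virtual parameter}. Finally, put
\[
\theta=\sum_{H\in\cA}a_H\frac{d\alpha_H}{\alpha_H},\qquad p'_\xi=p_\xi+\theta(\xi)\quad(\xi\in U).
\]
The form $\theta$ is closed, $N$-invariant and invariant under dilations. So $p\mapsto p'$ is a graded Poisson automorphism of $T^*U^\circ/N$.

\subsection{The virtualization map}

\begin{theorem}\label{thm:main}
Write $Z_l(U,N)$ as a subring of $\C(T^*U)^N$ using the momenta $p'$. Then $\cO(Y)=Z_l(U,N)$. Hence the normalization of $\cY(P,z)$ is a $\C^*$-equivariant Poisson morphism
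\[
E:\cZ_l(U,N)\longrightarrow\cZ_c(V,G).
\]
It lies over the natural map $U/N\times U^*/N\to V/G\times V^*/G$.
\end{theorem}

\begin{proof}
Both rings are normal. By \eqref{equidim} for the first and (B3) for the second, every prime divisor of their spectra has image of codimension at most one in $U/N$. Each ring is therefore the intersection of its localizations at the prime ideals of $\C[U]^N$ of height at most one. Over $U^\circ/N$ both varieties are $T^*U^\circ/N$. It remains to compare them at the generic point of each $H\in\cA$.

Put $Q=G_H$ and $e=e_H$. The open set $U(H)=U\cap V(Q)$ contains $U^\circ$ and the generic point of $H$, and $U(H)/N_H\to U/N$ is \'etale. Let $\cO$ be the local ring of $U/N_H$ at the generic point of $H$. By faithful flatness we may compare the two rings after tensoring with $\cO$, inside $\C(T^*U)^{N_H}$. Write $x=\alpha_H$, choose $\xi\in U\cap V_Q$ with $x(\xi)=1$, and put $p=p_\xi$ and $p'=p'_\xi$. Then $x^e$ is a uniformizer of $\cO$.

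\smallskip
\noindent\textbf{Step I.} \textit{Levi restriction in $G$.} The variety
\[
Y_H=Y\times_{U/N}U(H)/N_H
\]
is \'etale over $Y$. It is thus normal, and it has $T^*U^\circ/N_H$ as a dense open subset. It is finite over $\cZ_c(V,G)\times_{V/G}V(Q)/Q$, which is $\cZ_c(V,Q)|_{V(Q)}$ by Lemma \ref{lem:levi}. By \eqref{trans}, this finite map restricts on $T^*U^\circ/N_H$ to the chart of Proposition \ref{prop:leaves} for the group $Q$. So $Y_H$ is the normalization of the part over $V(Q)/Q$ of the leaf closure defined by $(P,z)$ in $\cZ_c(V,Q)$.

By \eqref{product}, that leaf closure is the product of $T^*H$ and the surface of Subsection \ref{sec:param}. Proposition \ref{prop:rank1} now gives
\begin{equation}\label{ringY}
\cO(Y)\otimes\cO=\cO\big[\,p_h\ (h\in H),\ \ xp,\ \ x^{-e}f_H(xp)\,\big].
\end{equation}

\smallskip
\noindent\textbf{Step II.} \textit{Levi restriction in $N$.} Apply Lemma \ref{lem:levi} to $N_H\subset N$. By \eqref{product} and Example \ref{ex:cyclic},
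\begin{equation}\label{ringZ}
Z_l(U,N)\otimes\cO=\cO\Big[\,p'_h\ (h\in H),\ \ xp',\ \ x^{-e}\prod_i(xp'+l_{H,i})\,\Big].
\end{equation}
This includes the case $e=1$, where $l_{H,0}=0$.

\smallskip
\noindent\textbf{Step III.} \textit{Comparison.} Write $\theta=a_H\,dx/x+\theta'$. The form $\theta'$ is $N_H$-invariant and regular at the generic point of $H$. Hence $p'_h-p_h=\theta'(h)\in\cO$ for $h\in H$. The function $x\theta'(\xi)$ lies in $\cO$ and vanishes on $H$, so it equals $x^eu$ with $u\in\cO$. Thus $xp'=xp+a_H+x^eu$, and by \eqref{l},
\[
\prod_i(xp'+l_{H,i})=f_H(xp+x^eu)\equiv f_H(xp)\pmod{x^e\cO[xp]}.
\]
The rings \eqref{ringY} and \eqref{ringZ} are therefore equal. This proves that $\cO(Y)=Z_l(U,N)$.

\smallskip
The map $E$ is compatible with $\pi$ by construction. For $\pi^*$, let $g\in\C[V^*]^G$ be homogeneous of degree $m$. The element $E^*(g(y))$ has degree $-m$, and by Lemma \ref{lem:symbol} its order is at most $m$. By (B1) it lies in $\C N\otimes\C[y']_m$, where $y'$ denotes the Dunkl elements of $(U,N,l)$. Such an element is determined by its part of order $m$, which here is $g|_{U^*}$. Hence $E^*(g(y))=g|_{U^*}(y')$.
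\end{proof}

\section{Folding and virtualization}\label{sec:fold}

\subsection{Leaves of fixed loci}
Let $W\subset\GL(V)$ be a complex reflection group with parameter $c$. Let $\Gamma$ be a finite subgroup of the normalizer of $W$ which contains $W$ and fixes $c$. Write $Z=Z_c(V,W)$, and give the fixed locus $\cZ^\Gamma$ its reduced structure.

The restriction $Z^\Gamma\to\cO(\cZ^\Gamma)$ is surjective. The ideal of $\cZ^\Gamma$ in $Z$ is the radical of the ideal generated by the nontrivial isotypic components, so it is stable under brackets with $Z^\Gamma$. Thus $\cZ^\Gamma$ is a closed Poisson subvariety of $\cZ/\Gamma$. This is the Poisson structure considered in \cite{Bo1}.

Extend $c$ by zero to the reflections of $\Gamma$ outside $W$. The Dunkl elements do not change, so (B2) gives
\begin{equation}\label{quotient}
\cZ_c(V,W)/\Gamma=\cZ_c(V,\Gamma).
\end{equation}

\begin{theorem}\label{thm:fold}
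Let $\cY$ be the closure of a symplectic leaf of $\cZ_c(V,W)^\Gamma$. Let $b\in V$ lie over a general point of $\pi(\cY)$, and put $U=V^{\Gamma_b}$. There is a cuspidal point $z$ of $\cZ_c(V_{\Gamma_b},\Gamma_b)$ such that the normalization of $\cY$ is isomorphic, as a Poisson variety with $\C^*$-action, to $\cZ_l(U,N)$. Here
\[
N=\{w\in W: wU=U,\ wz=z\}/W_b,
\]
and $l$ is the virtual parameter of $(\Gamma_b,z)$.
\end{theorem}

\begin{proof}
By \eqref{quotient}, $\cY$ is a leaf closure of $\cZ_c(V,\Gamma)$. By Proposition \ref{prop:leaves} it has the form $\cY(\Gamma_b,z)$, and Theorem \ref{thm:main} applies. The orbit $Wb$ is stable under $\Gamma$, so $\Gamma=W\Gamma_b$. The normalizer of $\Gamma_b$ is the stabilizer of $U$. The group \eqref{data} is therefore the one stated.
\end{proof}

\begin{remark}
To recover the notation of \cite{Bo1}, take $\Gamma=\langle W,\tau\rangle$, with $\dim V^\tau$ maximal in the coset $W\tau$. By Springer's theory \cite{Sp,LS}, the fixed space of any element of this coset lies in a $W$-translate of $V^\tau$. We may thus take $b\in V^\tau$. With $P=W_b$, we get $\Gamma_b=P\langle\tau\rangle$ and $U=(V^P)^\tau$.

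If $w\in W$ preserves $U$, then $w\tau w^{-1}\in P\tau$. The same theory, applied to $P$, shows that some element of $Pw$ preserves $V^\tau$. So $N$ is the stabilizer of $z$ in the group induced on $U$ by the Lehrer--Springer group of $V^\tau$. This is the relative group of the leaf, and Theorem \ref{thm:fold} is \eqref{conj}.
\end{remark}

\subsection{Regular automorphisms and families}\label{sec:regular}
For $b\in V$ and $\eta\in V^*$, consider the $Z$-module of \cite{BR},
\[
M(b,\eta)=\C_b\otimes_{\C[V]}\bH\otimes_{\C[y]}\C_\eta .
\]
By (B1) it has basis $W$, and $Z$ acts by matrices that are polynomial in $(b,\eta)$. On $M(0,0)=\C W$ this action commutes with left and right multiplication. So $Z$ acts on the block $\End(\chi)$, for $\chi\in\Irr W$, through a point $z_\chi\in\cZ$. The fibers of $\chi\mapsto z_\chi$ are the \textit{Calogero--Moser families} \cite{Go}. By (B4),
\begin{equation}\label{omega}
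\eu(z_\chi)=-\omega_\chi,\qquad\text{where }\ \omega_\chi=\sum_sc(s)\frac{\chi(s)}{\chi(1)}.
\end{equation}

Now let $\tau$ be an element of finite order in the normalizer of $W$ which fixes $c$ and is \textit{regular}, meaning that $U=V^\tau$ meets $V^\reg$. Put $\Gamma=\langle W,\tau\rangle$. Then $\langle\tau\rangle$ is a parabolic subgroup of $\Gamma$, on whose reflections $c$ vanishes. Take for $z$ the origin. We have $U^\circ=U\cap V^\reg$, and $N$ is the centralizer $W^\tau$, which is a reflection group on $U$ \cite{Sp}. Theorem \ref{thm:main} gives a finite map
\[
E:\cZ_l(U,W^\tau)\to\cZ_c(V,W)^\tau .
\]
Its image is the closure of the part of the fixed locus lying over $V^\reg$. We call it the \textit{principal component}.

For a $\tau$-stable $\chi\in\Irr W$, let $\tilde\chi$ be an extension to $\Gamma$. The number $|\tilde\chi(\tau)|^2$ is the trace of conjugation by $\tau$ on $\End(\chi)$. Bonnaf\'e \cite{Bo2} showed that the left side of the next formula is nonzero exactly at the points of the principal component, and he conjectured the equality.

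\begin{theorem}\label{thm:fam}
For every point $o\in\cZ_c(V,W)$ fixed by $\C^*$ and by $\tau$,
\[
\sum_{\substack{\chi\in\Irr(W)^\tau\\ z_\chi=o}}|\tilde\chi(\tau)|^2
=\sum_{\substack{\psi\in\Irr(W^\tau)\\ E(z_\psi)=o}}\psi(1)^2 .
\]
\end{theorem}

\begin{proof}
For $(b,\eta)\in U\times U^*$, conjugation by $\tau$ acts on $M(b,\eta)$, compatibly with its action on $Z$. It permutes the basis $W$, so its trace is $|W^\tau|$. For $(b,\eta)$ near $(0,0)$, let $M_o(b,\eta)$ be the summand supported near $o$. It is $\tau$-stable and varies continuously. The trace of $\tau$ on it is therefore constant, and equal to the left side of the formula.

We compute this trace at a general $(b,\eta)$, with $b$ and $\eta$ regular for $W$. The action of $Z$ then comes from the commuting operators
\[
p_\xi\cdot w=\langle w\eta,\xi\rangle\,w-\sum_sc(s)\frac{\alpha_s(\xi)}{\alpha_s(b)}\,sw .
\]
Their joint spectrum is simple when $b$ is replaced by a large multiple, and hence for general $(b,\eta)\in U\times U^*$. So $M(b,\eta)$ is a sum of $|W|$ lines, one for each point of the fiber of $\cZ$ over $(b,\eta)$. In the same way, the fiber of $\cZ_l(U,W^\tau)$ over $(b,\eta)$ has $|W^\tau|$ points.

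A point of the first fiber is the class of a unique pair $(b,p)\in T^*V^\reg$, and it is fixed by $\tau$ exactly when $p\in U^*$. Since $\eta$ is regular, $W\eta\cap U^*=W^\tau\eta$. By the last assertion of Theorem \ref{thm:main}, $E$ is thus a bijection from the second fiber onto the fixed points of the first.

So $\tau$ preserves exactly $|W^\tau|$ of the lines, and acts on each by a root of unity. The total trace is $|W^\tau|$, so all these roots equal $1$. The trace on $M_o(b,\eta)$ is therefore the number of points of the second fiber near $E^{-1}(o)$. This number is the dimension of the summand, supported near $E^{-1}(o)$, of the corresponding module for $(U,W^\tau,l)$. At $(0,0)$ that dimension is the right side of the formula.
\end{proof}

\begin{corollary}\label{cor:param}
Let $\tau$ be regular, let $H\in\cA$, and let $Q$ be the pointwise stabilizer of $H$ in $W$. A number $\omega$ occurs among the $l_{H,i}$ with multiplicity
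\[
\sum_{\chi\in\Irr(Q)^\tau,\ \omega_\chi=\omega}|\tilde\chi(\tau)|^2 .
\]
In particular $l$ can be chosen to depend linearly on the $\tau$-stable parameter $c$.
\end{corollary}

\begin{proof}
The pointwise stabilizer of $H$ in $\Gamma$ is $Q\langle\tau\rangle$. Apply Theorem \ref{thm:fam} to $Q$ and $\tau$, acting on a stable complement of $H$. The centralizer is then cyclic of order $e_H$, and $E^*(\eu)=xp=xp'-a_H$. By \eqref{omega}, this function takes the value $-m_{H,i}$ at the point attached to the character $\det^i$. Summing the theorem over the points $o$ with $\eu(o)=-\omega$ gives the stated multiplicities for the $m_{H,i}$.

It follows that $\sum_im_{H,i}$ is the trace of $w\mapsto\sum_sc(s)\,s\tau w\tau^{-1}$ on $\C Q$. This trace is zero, because $s\tau w\tau^{-1}=w$ would force $\det s=1$. Hence $a_H=0$ and $l_{H,i}=m_{H,i}$. The $\omega_\chi$ are linear in $c$, and the multiplicities add when two of them become equal. This gives the last assertion.
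\end{proof}

\subsection{Virtualization examples}\label{sec:examples}

\begin{example}
Let $W$ be a Weyl group of type $A$, $D$ or $E$, with $c=1$, and let $\tau$ be an automorphism of its Dynkin diagram. It fixes a point of the fundamental chamber, so it is regular. The simple reflections of $W^\tau$ are the longest elements $w_J$ of the subgroups $W_J$, where $J$ runs over the $\tau$-orbits of nodes.

For the wall of $w_J$ we have $Q=W_J$ and $e_H=2$. The trivial and sign characters of $W_J$ have $\omega_\chi=\pm\ell(w_J)$, and they already account for total multiplicity $2$. So we may take
\[
l(w_J)=\ell(w_J),
\]
which is the quasi-split weight function of \cite[Chapter 16]{Lu}. For the folding $A_{2n-1}\to C_n$ used in \cite{ATT}, it takes the value $2$ on the first $n-1$ nodes and $1$ on the last. For $E_6\to F_4$ its values are $1,1,2,2$.
\end{example}

\begin{example}
Let $W$ have type $E_8$, with $c=1$. Let $w$ be a regular element of order $3$, let $\zeta$ be a primitive cube root of unity, and put $\tau=\zeta^{-1}w$. Then $\cZ^\tau$ is the fixed locus of $\mu_3\subset\C^*$, and $W^\tau$ is the group $G_{32}$. Each $Q$ has type $A_2$, and $\tau$ acts on it as conjugation by a $3$-cycle. The three characters of $Q$ have $|\tilde\chi(\tau)|=1$ and $\omega_\chi=3,0,-3$. The principal component therefore has as its normalization the Calogero--Moser space of $G_{32}$ with $(l_{H,i})=(3,0,-3)$.
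\end{example}

\section{Leaves of deformed symplectic singularities}\label{sec:sing}

A \textit{conical symplectic singularity} is a variety $X_0=\Spec A_0$ with symplectic singularities \cite{Bea}, such that $A_0$ is nonnegatively graded, with $\C$ in degree zero, and the bracket has degree $-d<0$. A \textit{filtered deformation} of $X_0$ is a filtered Poisson algebra $A$, with $\{A_{\le i},A_{\le j}\}\subset A_{\le i+j-d}$, whose associated graded algebra is $A_0$. We use the following results.
\begin{itemize}
\item[(S1)] The variety $X_0$ has finitely many leaves. Their closures are its irreducible closed Poisson subvarieties, and the normalizations of these have symplectic singularities \cite{Ka1}. The bracket of a Poisson variety extends to its normalization \cite{Ka2}.
\item[(S2)] A normal variety with a symplectic form on its smooth locus has symplectic singularities if and only if it is Kawamata log terminal (klt) \cite{Bea,Na1}. A normal finite cover of a klt variety which is \'etale in codimension one is klt \cite[Proposition 5.20]{KM}.
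\item[(S3)] Let $S$ be a reduced divisor in a normal variety $\cX$, with $K_\cX+S$ Cartier. If the normalization of $S$, with its different, is klt, then $(\cX,S)$ is purely log terminal near $S$, and $S$ is normal. This is inversion of adjunction \cite[Theorem 4.9]{Ko}, together with \cite[Proposition 5.51]{KM}.
\item[(S4)] Let $\mathbb U$ be a symplectic vector space and $N\subset\mathrm{Sp}(\mathbb U)$ a finite group. The filtered deformations of $\mathbb U/N$ are exactly the centers of the symplectic reflection algebras of $(\mathbb U,N)$ at $t=0$ \cite{Na2,Bel2,Lo2}.
\end{itemize}

For coadjoint orbits of semisimple Lie algebras, a statement of the following kind was proved by Losev \cite{Lo2}. For symplectic reflection algebras, Martino \cite{Mar} proved that the associated variety of a leaf closure is irreducible.

\begin{theorem}\label{thm:sing}
Let $A$ be a filtered deformation of $X_0$. Let $Y$ be the normalization of an irreducible closed Poisson subvariety $\cY\subset\Spec A$.
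\begin{enumerate}
\item $\cO(Y)$ is a filtered deformation of a conical symplectic singularity $S$. There is a finite map from $S$ onto the closure of a leaf of $X_0$, \'etale over that leaf.
\item Suppose that $X_0=\mathbb V/G$, with $G\subset\mathrm{Sp}(\mathbb V)$ finite. Then there are a parabolic subgroup $P\subset G$ and a subgroup $N\subset N_G(P)/P$ such that $\cO(Y)$ is the center of a symplectic reflection algebra of $(\mathbb V^P,N)$ at $t=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $n=\dim Y$. Let $B\subset\cO(\cY)[h]$ be the Rees algebra of the filtration induced on $\cO(\cY)$. It is a graded Poisson $\C[h]$-algebra, and $B/hB$ is a quotient of $A_0$. Adjoin $s=h^{1/m}$, give $s$ degree one, and let $\cX$ be the normalization of $\Spec B[s]$.

Choose $m$ divisible by the multiplicities of the divisor of $h$ on the normalization of $\Spec B$. By Abhyankar's lemma, the divisor $S=\{s=0\}$ is then generically reduced. It is reduced because $\cX$ is normal. The ring $\cO(\cX)$ is nonnegatively graded, with $\C$ in degree zero, and it is a Poisson $\C[s]$-algebra by (S1). We have $\cX\setminus S\simeq Y\times\C^*$, so $\cO(Y)=\cO(\cX)/(s-1)$ is filtered, with associated graded algebra $\cO(S)$. The main point is to show that $S$ is normal.

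The map $S\to X_0$ is finite and Poisson. Each irreducible component of $S$ has dimension $n$, so by (S1) it maps onto the closure of a leaf $L_i$ of dimension $n$. Let $S^\circ$ be the preimage of the union of these leaves. Leaves have even dimension, so $\dim(S\setminus S^\circ)\le n-2$.

Let $\cX^\circ$ be the open set of points at which $\det(\{f_i,f_j\})\ne0$ for some functions $f_1,\dots,f_n$. It contains $S^\circ$. Its complement is a closed cone meeting $S$ in dimension at most $n-2$, and so has codimension at least two in $\cX$.

The singular locus of a reduced Poisson variety is a Poisson subvariety, and a Poisson subvariety meeting $\cX^\circ$ has dimension at least $n$. Applying this to the fibers of $s$, we see that they are smooth and symplectic along $\cX^\circ$. Hence $\cX^\circ$ is smooth over the $s$-line, with trivial relative canonical bundle. It follows that $K_\cX\sim0$. Since $\cX$ and $S$ are smooth at the codimension one points of $S$, the different on the normalization of $S$ is zero.

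The map $S^\circ\to\bigcup_iL_i$ is finite. It is a Poisson map between symplectic manifolds of the same dimension, so it is \'etale. Thus each component of the normalization of $S$ is a finite cover, \'etale in codimension one, of the normalization of some $\overline{L_i}$. It is klt by (S1) and (S2). By (S3), $S$ is normal. Being a cone, it is connected, and therefore irreducible. By (S2) it is a conical symplectic singularity. This proves (1).

In case (2), the leaf is $\mathbb U^\circ/(N_G(P)/P)$ for some parabolic $P$, where $\mathbb U=\mathbb V^P$ and $\mathbb U^\circ$ is the set of points with stabilizer $P$. The complement of $\mathbb U^\circ$ is a union of proper symplectic subspaces, so $\mathbb U^\circ$ is simply connected. Hence $S^\circ=\mathbb U^\circ/N$ for a subgroup $N$, and $S=\mathbb U/N$ by normality. The grading of $S$ lifts that of $X_0$, multiplied by $m$. After dividing the degrees by $m$, we may apply (S4).
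\end{proof}

\begin{remark}
Theorem \ref{thm:sing} covers fixed loci as well. If $\Gamma$ is a finite group of filtered Poisson automorphisms of $A$, then $A^\Gamma$ is a filtered deformation of $X_0/\Gamma$, which has symplectic singularities \cite{Bea}. As in Section \ref{sec:fold}, the fixed locus is a closed Poisson subvariety of $\Spec A^\Gamma$. In particular this gives a second proof that the left side of \eqref{conj} is a Calogero--Moser space, though without the description of $N$ and $l$.
\end{remark}

\section{Open questions and final remarks}

Theorem \ref{thm:fold} concerns normalizations, as does Bonnaf\'e's conjecture. We do not determine when $E$ is a closed embedding. We also do not prove that $N$ is generated by reflections for every irreducible component of a fixed locus; for arbitrary leaves this already fails at $c=0$. Both points belong to the earlier formulation in \cite{BR}. For the principal component of a regular automorphism, $N$ is a reflection group and Corollary \ref{cor:param} gives the linear dependence on $c$.

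For a general leaf, Proposition \ref{prop:rank1} and \eqref{omega} express the numbers $m_{H,i}$ through characters of a parabolic subgroup. It would be useful to have a rule, extending Corollary \ref{cor:param}, for which characters occur and with what multiplicities. For Weyl groups with equal parameters, such a rule would allow a comparison with the cyclotomic Hecke algebras of $d$-Harish-Chandra theory, as proposed in \cite{Bo3}.

\end{document}
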